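\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\I{\mathfrak I}
\newcommand\ii{\mathfrak i}
\newcommand\wt{\widetilde}
\newcommand\Int{\operatorname{int}}

\begin{document}

\title[Embedded minimal surfaces in $\R^4$]{Complete embedded minimal surfaces in $\R^4$ with arbitrary conformal structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every open surface with a conformal structure, orientable or not, admits a complete conformal minimal embedding into $\R^4$ (see Theorem \ref{th:main}). This answers a question of Alarc\'on, Forstneri\v c and L\'opez, who constructed such embeddings in $\R^5$. The dimension is optimal. Our embedding is proper in the complement of a discrete family of parallel planes, but we do not obtain properness in $\R^4$. We also show that every open non-orientable conformal surface admits a proper harmonic embedding into $\R^4$ (see Theorem \ref{th:harmonic}).
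\end{abstract}

\maketitle

\section{Introduction}

\subsection{A summary of the main results}

An immersion of a surface with a conformal structure into $\R^n$ is a \emph{conformal minimal immersion} if it preserves angles and is harmonic. It is \emph{complete} if it induces a complete metric, and it is an \emph{embedding} if it is a homeomorphism onto its image.

Alarc\'on, Forstneri\v c and L\'opez proved that every open Riemann surface has a proper conformal minimal embedding into $\R^5$ \cite{AFL16}. They extended this to non-orientable surfaces in \cite[Theorems 1.4 and 1.6]{AFL20}. In both works injectivity comes from general position. In $\R^4$ that argument leaves transverse double points, which survive small perturbations. Whether every conformal surface can nevertheless be embedded there is singled out as a major open problem in \cite[Section 1.3]{AFL20}.

The purpose of this paper is to solve that problem. We obtain:
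\begin{itemize}
\item complete conformal minimal embeddings of all open conformal surfaces into $\R^4$ (see Theorem \ref{th:main});
\item conformal minimal embeddings of all compact bordered conformal surfaces into $\R^4$ (see Corollary \ref{co:bordered});
\item proper harmonic embeddings of all open non-orientable conformal surfaces into $\R^4$ (see Theorem \ref{th:harmonic}).
\end{itemize}
Throughout, $N$ is a connected open surface, orientable or not and of arbitrary topological type, with a fixed conformal structure.

\subsection{Embedding theorems}

\begin{theorem}[Minimal embeddings in dimension four]\label{th:main}
There is a complete conformal minimal embedding $X\colon N\hookrightarrow\R^4$. It can be chosen such that, for some closed discrete set $\Sigma\subset\R^2$, it maps $N$ properly into $(\R^2\setminus\Sigma)\times\R^2$.
\end{theorem}

The dimension cannot be lowered. By Colding and Minicozzi \cite{CM} and Meeks and Rosenberg \cite{MR}, a complete simply connected embedded minimal surface in $\R^3$ is a plane or a helicoid, so it is never conformally the unit disc.

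\begin{corollary}[Bordered surfaces]\label{co:bordered}
Every compact conformal surface with nonempty smooth boundary, orientable or not, admits a conformal minimal embedding into $\R^4$.
\end{corollary}

To our knowledge, $5$ was until now the best dimension for general conformal types, with or without properness; see \cite{AF19} and the recent account in \cite[Section 1]{AF26}. In $\R^4=\C^2$ the main source of embedded examples has been complex curves. These realize all circle domains \cite{FW13}, and every orientable topological type if the conformal structure is not prescribed \cite{AL13}. However, it is not known whether every compact bordered Riemann surface embeds holomorphically in $\C^2$ \cite{AF23}. A properly embedded minimal M\"obius strip in $\R^4$ is given in \cite[Example 6.1]{AFL20}.

The stronger conjecture that $X$ can be chosen \emph{proper in $\R^4$} (see \cite[Problem 1.3]{AFL16} and \cite{AF19}) is not proved here. Our surfaces may accumulate on the planes $\Sigma\times\R^2$; see Remark \ref{rem:proper}. If conformality is dropped, we do get properness.

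\begin{theorem}[Proper harmonic embeddings]\label{th:harmonic}
There is a proper harmonic embedding $N\hookrightarrow\R^4$.
\end{theorem}

Greene and Wu \cite{GW} proved this with $\R^5$ in place of $\R^4$. For orientable $N$ the theorem is due to Alarc\'on and L\'opez \cite{AL22}, who left the non-orientable case open \cite[Remark 1.4]{AL22}.

\subsection{The method}

We write $X=(Y,W)\colon N\to\R^2\times\C$. In Section \ref{sec:Y} we cut $N$ into simply connected tiles along properly embedded lines. At the same time we construct a harmonic map $Y$ which takes each value near the images of these lines at most once. This uses the fact that the two components of $Y$ are independent real harmonic functions. Points near the lines are then never double points of $X$, whatever $W$ is. In Section \ref{sec:W} we choose $W$ so that $X$ is conformal and $W$ is close to a large univalent function on the remainder of each tile.

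Several ingredients have antecedents. Changing two components while fixing the others goes back to L\'opez and Ros \cite{LR}, and was developed in \cite{AFeL} and \cite[Section 4.2]{AFL20}. Choosing components in turn so that double points never appear is the strategy of \cite{AL22}, where a holomorphic function comes first and two harmonic ones follow. Confining uncontrolled behavior to places where a projection is injective is in the spirit of the exposed points of Forstneri\v c and Wold \cite{FW09}. The adjustment of periods is an instance of Gromov's convex integration \cite{Gromov}. The main new point is Proposition \ref{prop:Y}.

\section{Preliminaries}

A \emph{subsurface} of $N$ is a closed subset $E$ with piecewise smooth boundary $bE$. \emph{Lines} and \emph{rays} are properly embedded copies of $\R$ and $[0,\infty)$. A \emph{hole} of a closed set is a relatively compact component of its complement. A \emph{polygon} is a subsurface homeomorphic to a closed disc minus a nonempty finite set of boundary points. We write $\ii=\sqrt{-1}$.

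\subsection{Minimal immersions with two prescribed components}\label{sec:weier}

Let $\pi\colon\wt N\to N$ be the orientation double cover. It is a Riemann surface with an antiholomorphic involution $\I$, and it has two components if $N$ is orientable. For a function or differential $\phi$ on an $\I$-invariant set, put $\phi^*=\overline{\I^*\phi}$. We call a function $h$ \emph{odd} if $h^*=-h$.

Let $Y=(u,v)\colon N\to\R^2$ be harmonic. Then $Q=(\partial u)^2+(\partial v)^2$ is a holomorphic quadratic differential on $\wt N$ with $Q^*=Q$. Suppose that a holomorphic $1$-form $\omega$ satisfies
\begin{equation}\label{eq:omega}
\omega\,\omega^*=-Q.
\end{equation}
The form $\omega+\I^*\omega$ descends to a closed complex $1$-form on $N$. If this form equals $dW$, then $\partial W=\omega$ and $\partial\overline W=\omega^*$. Hence $X=(Y,\Re W,\Im W)$ is harmonic and $\sum_j(\partial X_j)^2=Q+\omega\omega^*=0$. Thus $X$ is a conformal minimal immersion whenever it is an immersion. Equation \eqref{eq:omega} is preserved when $\omega$ is multiplied by $e^h$ with $h$ odd and holomorphic.

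\begin{lemma}\label{lem:omega}
Assume that $Q\not\equiv0$, and let $\Delta\ge0$ be a divisor on $\wt N$ such that $\Delta+\I(\Delta)$ is the divisor of $Q$. Then \eqref{eq:omega} has a solution with divisor $\Delta$.
\end{lemma}

\begin{proof}
Over a small disc in $N$, choose $\omega$ with divisor $\Delta$ on one sheet and define it on the other by \eqref{eq:omega}. Two such local solutions differ by a section of the sheaf $\mathcal G$ on $N$ of holomorphic functions $\phi$ with $\phi\phi^*=1$. Let $\mathcal A$ be the sheaf of odd holomorphic functions. The exponential gives an exact sequence $0\to2\pi\ii\Z\to\mathcal A\to\mathcal G\to0$. We have $H^1(N,\mathcal A)=0$ because $\mathcal A$ is a direct summand of $\pi_*\mathcal O_{\wt N}$, and $H^2(N,\Z)=0$ because $N$ is open. So $H^1(N,\mathcal G)=0$, and the local solutions can be glued.
\end{proof}

\subsection{Approximation on closed sets}

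We use Scheinberg's extension of Arakelyan's theorem \cite{Sch78,Sch79}; see also \cite{FFW}.

\begin{theorem}[Scheinberg]\label{th:sch}
Let $F$ be a closed set in an open Riemann surface which can be covered by pairwise disjoint open sets of finite genus. Assume that the complement of $F$ in the one-point compactification is connected and locally connected. Then every continuous function on $F$ which is holomorphic in the interior is a uniform limit on $F$ of globally holomorphic functions.
\end{theorem}

Call $F\subset N$ \emph{admissible} if it is a closed subpolyhedron without holes whose components have finite topological type. Theorem \ref{th:sch} then applies to $\wt F=\pi^{-1}(F)$. Indeed, the components have disjoint regular neighborhoods of finite genus. Local connectedness holds because, for each compact polyhedron $L$, only finitely many components of the complement of $\wt F\cup L$ have a boundary point in $L$.

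Call $\kappa\colon F\to(0,\infty)$ a \emph{tolerance} if $|e^\psi|\le\kappa\circ\pi$ on $\wt F$ for some $\psi\in\mathcal O(\wt N)$. By Theorem \ref{th:sch}, it suffices to find such a $\psi$ which is continuous on $\wt F$ and holomorphic in its interior. In particular, every locally constant positive function is a tolerance.

\begin{lemma}\label{lem:approx}
Let $F$ be admissible and let $\kappa$ be a tolerance.
\begin{enumerate}[\rm(a)]
\item Every odd continuous function on $\wt F$ which is holomorphic in the interior can be approximated within $\kappa$ by odd holomorphic functions on $\wt N$.
\item Every function harmonic near $F$ can be approximated within $\kappa$ on $F$ by harmonic functions on $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Applying Theorem \ref{th:sch} to $ge^{-\psi}$ gives a holomorphic approximation $h$ of a given $g$ within $\kappa$. For (a), replace $h$ by $(h-h^*)/2$.

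For (b), note that $H_1(\wt F;\Z)$ injects into $H_1(\wt N;\Z)$ since $\wt F$ has no holes. Holomorphic $1$-forms on $\wt N$ can have arbitrary periods \cite{BS}. After subtracting a global harmonic function, the lift of the given function is therefore the real part of a holomorphic function near $\wt F$. Approximate the latter, take the real part, add back the global function, and average over $\I$.
\end{proof}

\subsection{Tongues and caps}

A \emph{tongue} is a subsurface $T$ with a conformal coordinate $\zeta=x+\ii y$ mapping it onto a half-plane $\{x\ge a\}$, $a\ge1$. No orientation is prescribed. A sufficiently thin regular neighborhood of a ray is conformally a closed half-plane: make it contain disjoint quadrilaterals across the ray whose moduli have infinite sum. Hence such a neighborhood contains tongues outside any given compact set.

We shall solve Dirichlet problems on subsurfaces which, outside a compact set, consist of finitely many half-strips $\{x\ge a,\ |y|\le R\}$. The rays $y=\pm R$ are the \emph{edges} of the half-strip. Such a subsurface is conformally a compact bordered surface minus finitely many boundary points. So bounded piecewise continuous data have a unique bounded solution, and the maximum principle holds for bounded harmonic functions. A bounded harmonic function vanishing on both edges of a half-strip decays exponentially there, together with its derivatives.

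Let $G$ be a connected subsurface bounded by finitely many lines. A \emph{cap} for $G$ is a finite, possibly empty, union $P$ of disjoint closed discs in $N\setminus\Int G$ with two properties: each disc meets $bG$, and each line of $bG$ meets $P$ in one interval or not at all.

\begin{lemma}[Cutting by rays]\label{lem:rays}
Let $G$ be as above and let $L\subset N$ be compact. There are a compact subsurface $C\subset N\setminus\Int G$, containing $L\setminus\Int G$ and meeting each line of $bG$ in one interval, and an integer $n_0$ with the following property. Given finitely many interior points of these intervals, at least $n_0$ on each, there are disjoint rays from these points into $N\setminus G$ which meet $C$ in initial arcs and cut $C$ into discs, each meeting $bG$.
\end{lemma}

\begin{proof}
Choose $C$ so that each of its components meets $bG$ and $G\cup C$ has no holes. Let $n_0$ be the first Betti number of $C$. Call $bC\setminus bG$ the frontier. Every boundary circle of $C$ meets the frontier.

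If a component of $C$ is not a disc, it contains a nonseparating arc from one of the given points to the frontier. Cutting along this arc lowers the Betti number, and every boundary circle still meets the frontier. After $n_0$ cuts only discs remain. Join the unused points to the frontier by further disjoint arcs.

Finally, prolong the arcs one at a time to rays in $N\setminus(G\cup C)$. This is possible because the components of this set are not relatively compact, and cutting along a ray preserves that property.
\end{proof}

\section{Harmonic maps which are injective along a system of lines}\label{sec:Y}

This section is devoted to the following result.

\begin{proposition}\label{prop:Y}
There are a harmonic map $Y\colon N\to\R^2$, an open set $O\subset\R^2$, and an exhaustion of $N$ by smoothly bounded subsurfaces $M_k\subset\Int M_{k+1}$, each bounded by finitely many lines, with the following properties.
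\begin{enumerate}[\rm(a)]
\item $Y$ is an injective immersion on $Y^{-1}(O)$, and $\overline{Y(bM_k)}\subset O$ for all $k$.
\item $M_1$ and the closures of the components of $M_{k+1}\setminus M_k$ are polygons. We call them \emph{tiles}.
\item Outside a compact set, $M_k$ is a finite union of half-strips. In each of them the lines of $bM_j$, $j\le k$, are horizontal, and for some constants $\alpha,\beta$ the difference $Y-(\alpha+\beta y,y)$ tends to $0$ with its first derivatives as $x\to\infty$.
\item $\inf\{|Y(p)|:p\notin M_k\}\to\infty$ as $k\to\infty$.
\end{enumerate}
\end{proposition}

\subsection{Stages}

\begin{definition}\label{def:stage}
A \emph{stage} $(E,R,Y)$ consists of a connected, smoothly bounded subsurface $E$ bounded by finitely many lines, a number $R\ge1$, disjoint tongues $T_1,\dots,T_m$, and a bounded smooth map $Y=(u,v)\colon E\to\R^2$, harmonic in $\Int E$, such that:
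\begin{enumerate}[\rm(S1)]
\item $E\cap T_i=\{|y|\le R\}$, and $E\setminus\bigcup_iT_i$ is relatively compact.
\item On each line of $bE$ we have $v=R$ or $v=-R$. On the edges of $E\cap T_i$ the map $Y$ equals
\[
\Theta_i=(\alpha_i+\beta_iy+w_i,\ y),
\]
where $\alpha_i,\beta_i\in\R$ and $w_i$ is a nonzero real multiple of $\Re(1/\zeta)$ or of $\arg\zeta$.
\item The derivative of $u$ along $bE$ has no zeros, and the images under $Y$ of the lines of $bE$ have pairwise disjoint closures.
\end{enumerate}
We set $G=E\cup\bigcup_iT_i$. Put $\mu=x$ on the tongues and $\mu=1$ elsewhere, and let $\|\phi\|_S=\sup_S\mu^2|\phi|$.
\end{definition}

For $x>R$, the signs of $\partial_x\Re(1/\zeta)$ on the edges $y=R$ and $y=-R$ are $(-,-)$, and those of $\partial_x\arg\zeta$ are $(-,+)$. Hence $w_i$ can realize any pair of directions of monotonicity on the two edges. In all cases there is $c>0$ such that
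\begin{equation}\label{eq:w}
|\partial_xw_i|\ge cx^{-2}\qquad\text{for $R/2\le|y|\le R$ and large $x$.}
\end{equation}

\begin{lemma}[Stable injectivity on a collar]\label{lem:collar}
Let $(E,R,Y)$ be a stage. For every sufficiently small $\delta>0$ the set $\{|v|\ge R-6\delta\}$ is a collar of $bE$, and there is $\epsilon>0$ with the following property. Put $S=\{|v|\le R-\delta\}$. If $\wt Y=(\wt u,\wt v)$ is harmonic near $S$ and $\|\wt Y-Y\|_S<\epsilon$, then $\wt Y$ is an injective immersion on
\[
\{p\in S:R-5\delta<|\wt v(p)|<R-3\delta\}.
\]
\end{lemma}

\begin{proof}
By Hopf's lemma $dv\ne0$ along $bE$, so by (S3) the map $Y$ is an immersion near $bE$. In $E\cap T_i$ the difference $Y-\Theta_i$ decays exponentially with its derivatives, and the Jacobian of $\Theta_i$ is $\partial_xw_i$. Together with \eqref{eq:w} and the maximum principle, this shows that for small $\delta$ the set $\{|v|\ge R-6\delta\}$ is a collar on which $Y$ is an immersion. We take its fibers transverse to the level curves of $v$ and vertical for large $x$. By (S3), for small $\delta$ the images of its components are at positive distance from each other.

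Let $\epsilon<\delta$. The set in the statement then lies in $B=\{R-6\delta\le|v|\le R-2\delta\}$. Interior estimates give $|d(\wt Y-Y)|=O(\epsilon\mu^{-2})$ on $B$. By \eqref{eq:w}, for small $\epsilon$ the Jacobian of $\wt Y$ has no zeros on $B$. Moreover, $\wt v$ is strictly monotone on each fiber of $B$, and different components of $B$ have disjoint images.

For $R-5\delta<|r|<R-3\delta$, the level set $\{\wt v=r\}$ meets each component of $B$ in a single line or not at all. Along such a line $\wt u$ is strictly monotone, since the Jacobian has no zeros. This proves the lemma.
\end{proof}

For $\delta$ as in the lemma, we fix a smoothly bounded subsurface $M\subset S$ obtained by removing a collar from $E$. We require that $|v|$ differ from $R-4\delta$ by less than $\delta/4$ on $bM$, and that $bM=\{|y|=R-4\delta\}$ in each tongue for large $x$.

\subsection{The inductive step}

\begin{lemma}\label{lem:step}
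Let $(E,R,Y)$, $\delta$, $S$ and $M$ be as above, let $U>\sup_E|u|$, and put
\[
\Pi=\{(u,v)\in\R^2:u\le U,\ |v|\le R-2\delta\}.
\]
Let $P$ be a cap for $G$, let $L\subset\Int(G\cup P)$ and $L'\subset N$ be compact, and let $\epsilon>0$. Then there are a stage $(E',R',Y')$ with $R'\ge R+1$, and a cap $P'$ for its set $G'$, such that:
\begin{enumerate}[\rm(i)]
\item $S\cup L\subset\Int E'$ and $\|Y'-Y\|_S<\epsilon$;
\item $Y'(E'\setminus S)\cap\Pi=\varnothing$;
\item each $T_i$ contains a tongue of the new stage with the same $\zeta$ and $\Theta_i$;
\item the closures of the components of $E'\setminus M$ are polygons;
\item $L'\subset\Int(G'\cup P')$.
\end{enumerate}
\end{lemma}

\begin{proof}
All norms refer to the weight $\mu$ of the given stage. Write $T_i=\{x\ge a_i\}$.

\smallskip
\emph{Step 1: Leaving $\Pi$.}
Reflect $Y-\Theta_i$ repeatedly in the edges of $E\cap T_i$. This extends $Y$ harmonically to $\Int G$. The extension satisfies $|v|\ge R$ where $|y|\ge R$, and $Y-\Theta_i$ decays exponentially in $x$, uniformly in $y$.

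Remove two thin collars from $G$ to get subsurfaces $A\subset\Int A'$ and $A'\subset\Int G$, with $S\subset\Int A$ and $\{x\ge a_i+1\}\subset A$. Extend $P$ across the thinner collar to a cap $P_1$ for $A'$. Then $P_1\cap A=\varnothing$, and we may assume that $L\subset\Int(A'\cup P_1)$.

The sets $A'$ and $A\cup P_1$ are admissible. Every positive multiple of $\mu^{-3}$ is a tolerance on them. To see this, apply Theorem \ref{th:sch} to $-3\log\zeta$, or its conjugate, on the lifted tongues, and subtract a large constant. Lemma \ref{lem:approx}(b) therefore gives a harmonic map $Y^1=(u^1,v^1)$ on $N$ with
\[
\mu^3|v^1-v|\le\epsilon_1\ \text{ on }A',\qquad
\mu^3|u^1-u|\le\epsilon_1\ \text{ on }A,\qquad
u^1\ge U+1\ \text{ on }P_1,
\]
where $\epsilon_1<\min\{\delta/2,\epsilon/4\}$. Since $|v|>R-\delta$ on $A'\setminus S$, we get
\begin{equation}\label{eq:avoid}
Y^1\big((A'\cup P_1)\setminus S\big)\subset\{|v|\ge R-\tfrac32\delta\}\cup\{u\ge U+1\}.
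\end{equation}
The set on the right is at positive distance from $\Pi$. Also, $Y^1-\Theta_i=O(x^{-3})$ on $\{x\ge a_i+1\}$.

\smallskip
\emph{Step 2: Widening the old half-strips.}
Fix $\rho>R$ such that $P_1\cup L$ meets the tongues only where $|y|<\rho$. Remove the parts $|y|>\rho$ of the tongues from $A'\cup P_1$ and round off the corners. This gives a smoothly bounded $\Omega_0\subset A'\cup P_1$ which contains $S\cup L$ in its interior and on which $Y^1$ is bounded.

By (S3) the affine functions $\alpha_i+\beta_iy$ are pairwise distinct. Choose
\[
R'>1+\max\{\rho,\ \sup\nolimits_{\Omega_0}|v^1|\}
\]
so that they take pairwise distinct values at $R'$, and also at $-R'$.

For a large number $a\ge4R'$, let $\Omega\supset\Omega_0$ be smoothly bounded, equal to $\{|y|\le R'\}$ where $x\ge a$, and equal to $\Omega_0$ away from the regions $\{x>a-1,\ |y|\le R'\}$. Define a continuous map $\varphi\colon b\Omega\to\R^2$ to be $\Theta_i$ where $x\ge a-1$, a convex combination of $\Theta_i$ and $Y^1$ where $a-2\le x\le a-1$, and $Y^1$ elsewhere. Its values lie in a compact set
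\[
\mathcal K\subset\{|v|\le R'\}\setminus\Pi
\]
which does not depend on $a$.

Let $Z$ solve the Dirichlet problem on $\Omega$ with data $\varphi$. The boundary values of $Z-Y^1$ are $O(x^{-3})$ and are supported in $\{x\ge a-2\}$. Hence $Z-Y^1=O(a^{-3})$ on $\Omega$. On the half-strips $x\ge a$ we have $\frac12x^{-2}\le\Re\zeta^{-2}\le x^{-2}$, so the maximum principle bounds $|Z-Y^1|$ there by a constant times $a^{-1}\Re\zeta^{-2}$. Thus $\|Z-Y^1\|_\Omega=O(1/a)$. For large $a$ we conclude from \eqref{eq:avoid} that
\begin{equation}\label{eq:good}
\|Z-Y\|_S<\epsilon\qquad\text{and}\qquad\overline{Z(\Omega\setminus S)}\cap\Pi=\varnothing.
\end{equation}

\smallskip
\emph{Step 3: Moving the boundary values to the lines $v=\pm R'$.}
For each $(u,v)\notin\Pi$, the set of $s\in\R$ with $u+sv>U+|s|(R-2\delta)$ is a nonempty interval. A partition of unity gives a continuous function $s\colon\mathcal K\to\R$ and a number $c>0$ such that the affine functions
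\[
\ell_z(u,v)=u+s(z)v-U-|s(z)|(R-2\delta),\qquad z\in\mathcal K,
\]
satisfy $\ell_z(z)\ge4c$. Note that $\ell_z\le0$ on $\Pi$. The level line of $\ell_z$ through $z$ meets the lines $v=\pm R'$ in points $q^\pm(z)$, and $z$ lies between them.

Let $I$ be the union of the closures of the images under $\Theta_i$ of the edges $\{x\ge a,\ y=\pm R'\}$. Since $c$ does not depend on $a$, we can now fix $a$ so that \eqref{eq:good} holds and these closures are disjoint segments of total length less than $c$. Call a point \emph{allowed} for $z$ if it lies outside $I$, on the same horizontal line as $q^+(z)$ or $q^-(z)$, and within distance $c$ of that point. Every $z\in\mathcal K$ is a convex combination of points allowed for $z$, and $\ell_z\ge3c$ at all such points.

Let $J$ be $b\Omega$ minus the edges $\{x>a\}$. It consists of one compact interval on each line of $b\Omega$. Divide $J$ into intervals of length less than $1/n$. In each of them pick a point $p$, write $\varphi(p)$ as a convex combination of allowed points, and subdivide the interval in the corresponding proportions. Assigning these points to the subintervals defines a step function $\varphi_n$ on $J$. By inserting intervals of total length less than $1/n$, we arrange that:
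\begin{itemize}
\item the two extreme intervals of each component of $J$ carry the values of $\varphi$ at the respective endpoints, and all other inserted values are allowed for $\varphi(p)$, where $p$ is the nearby chosen point;
\item the second component of $\varphi_n$ changes sign at every jump;
\item the number of jumps on each component of $J$ is at least $n$.
\end{itemize}
Put $\varphi_n=\varphi$ off $J$, and let $Z_n$ solve the Dirichlet problem with data $\varphi_n$.

The maps $\varphi_n$ are uniformly bounded and converge weakly to $\varphi$. The differences $Z_n-Z$ vanish on the edges $\{x>a\}$. Hence $\|Z_n-Z\|_B\to0$ for every closed set $B\subset\Omega\setminus J$, and in particular for $B=S$.

Now let $p\in J$ and $z=\varphi(p)$. By continuity of $s$ and $\varphi$, we have $\ell_z\circ\varphi_n>2c$ on a fixed neighborhood of $p$ in $b\Omega$ for all large $n$. By uniform boundedness, $\ell_z\circ Z_n>c$ on a fixed neighborhood of $p$ in $\Omega$. Cover $J$ by finitely many such neighborhoods and use uniform convergence on the rest of $\Omega$. It follows that \eqref{eq:good} holds for $Z_n$ when $n$ is large.

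\smallskip
\emph{Step 4: Opening the jumps into new half-strips.}
Let $G_0$ be the union of $\Omega$ and the tongues $\{x\ge a\}\subset T_i$. Apply Lemma \ref{lem:rays} to $G_0$ and a compact neighborhood of $L'\cup J$, obtaining $C$ and $n_0$. Fix $n\ge n_0$ such that \eqref{eq:good} holds for $Z_n$. Take the rays given by that lemma from the jump points $p_j$ of $\varphi_n$.

Choose disjoint thin regular neighborhoods $V_j$ of these rays in $N\setminus\Int G_0$. We take each of them conformally a half-plane, and attached smoothly to $\Omega$ along a short interval around $p_j$, its \emph{base}. Choose a tongue $T_j'\subset V_j\setminus C$ on which $x>R'$. Narrow $V_j$ outside $C$ to a smoothly bounded $V_j'$ which consists of a compact part and the half-strip $\{|y|\le R'\}\subset T'_j$. Set
\[
E'=\Omega\cup\bigcup\nolimits_jV_j'.
\]
Its tongues are the $T_j'$ and the shrunken $T_i$. The closure $P'$ of $C\setminus\bigcup_jV_j$ is a cap for $G'$ satisfying (v).

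Each line of $bE'$ corresponds to one interval on which $\varphi_n$ is constant. It contains an old edge exactly when this interval is extreme. Given a small $\eta>0$, we choose smooth boundary data $(u',v')$ on $bE'$ with the following properties:
\begin{itemize}
\item $v'=\pm R'$ is the second component of $\varphi_n$ on the corresponding interval;
\item $(u',v')=\Theta_i$ on the old edges, and elsewhere $u'$ is within $\eta$ of the first component of $\varphi_n$ on that interval;
\item conditions (S2) and (S3) hold.
\end{itemize}
To do so, assign to each line a short range of values of $u'$ and a direction of monotonicity. On a line with an old edge we continue the monotone function already given there. The images can be given disjoint closures because the values of $\varphi_n$ on nonextreme intervals lie outside $I$. In each $T_j'$, choose the sign of $y$ to agree with that of $v'$. Then choose $\alpha$ and $\beta$ to give the required limits on the two edges, and a small $w$ to give the required directions of monotonicity.

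Let $Y'$ solve the Dirichlet problem on $E'$ with these data. Then $(E',R',Y')$ is a stage satisfying (iii).

Now let $\eta$ and the lengths of the bases tend to $0$. On $b\Omega$, the difference $Y'-Z_n$ is uniformly bounded, vanishes on the old edges, and is at most $\eta$ off the bases. So it tends to $0$ in the weighted norm on each closed subset of $\Omega$ containing no $p_j$. This gives (i), and it gives (ii) away from the points $p_j$ and the sets $V_j'$.

The cluster set of $Z_n$ at $p_j$ is the segment joining the two one-sided values of $\varphi_n$. By \eqref{eq:good}, this segment has an open convex neighborhood $\mathcal C_j$ disjoint from $\Pi$. Fix a small half-disc $B_j\subset\Omega$ about $p_j$ with $Z_n(B_j)\Subset\mathcal C_j$. Eventually $Y'$ maps the boundary of $B_j\cup V_j'$ into a compact subset of $\mathcal C_j$. By the maximum principle it maps $B_j\cup V_j'$ into $\mathcal C_j$. This completes the proof of (ii).

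Finally, $A'\setminus\Int M$ consists of strips, one for each line of $bM$. Each strip meets $P_1$ in at most one interval, so the components of $(A'\cup P_1)\setminus\Int M$ are polygons. Trimming and widening the tongues and attaching the $V_j'$ preserve this property. Hence (iv) holds.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Y}}

Let $\varnothing=L_1\subset L_2\subset\cdots$ be compact sets exhausting $N$. For the first stage, attach two sets $V_j'$ to a closed disc as in Step 4, take $R_1=1$, and solve a Dirichlet problem with data satisfying (S2) and (S3). Its cap is empty.

Suppose that $(E_k,R_k,Y_k)$, $Y_k=(u_k,v_k)$, has been constructed, with a cap $P_k$ such that $L_k\subset\Int(G_k\cup P_k)$. Choose $\delta_k<1/10$ and $\epsilon_k$ as in Lemma \ref{lem:collar}, with associated sets $M_k\subset S_k$. We may assume that $\epsilon_k<\frac12\min_{j\le k}\delta_j$. For $k>1$ we may also assume that $S_{k-1}\cup L_{k-1}\subset\Int M_k$, because the supremum of $|v_k|$ on this set is less than $R_k$. Choose $U_k>\sup|u_k|+2$, with $U_k>U_{k-1}+1$ if $k>1$.

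Apply Lemma \ref{lem:step} with $U=U_k$, $L=L_k$ and $L'=L_{k+1}$ to obtain the next stage. For $j\le k$, the weight of stage $j$ is bounded on $S_j$ by a constant times the weight of stage $k$, by (iii). We can therefore arrange that
\[
\|Y_{k+1}-Y_k\|_{S_j}<2^{j-k-1}\epsilon_j\qquad(j\le k),
\]
where the norm is that of stage $j$. The limit $Y=\lim Y_k$ is harmonic on $N$, and $\|Y-Y_k\|_{S_k}<\epsilon_k$ for every $k$.

The sets
\[
\Pi_k^-=\{u\le U_k-1,\ |v|\le R_k-3\delta_k\}
\]
increase and exhaust $\R^2$. On $S_{k+1}\setminus S_k$, property (ii) and the estimate $|Y-Y_{k+1}|<\delta_k$ show that $Y$ omits $\Pi_k^-$. Hence
\begin{equation}\label{eq:preimage}
Y^{-1}(\Pi_k^-)\subset S_k\subset M_{k+1},
\end{equation}
which proves (d).

Let $O$ be the union of the pairwise disjoint sets
\[
O_k=\{|u|<U_k-1,\ R_k-5\delta_k<|v|<R_k-3\delta_k\}\subset\Pi_k^-.
\]
By \eqref{eq:preimage} and Lemma \ref{lem:collar}, $Y$ is an injective immersion on each $Y^{-1}(O_k)$. The choice of $M_k$ gives $\overline{Y(bM_k)}\subset O_k$. This proves (a).

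Property (b) follows from (iv), since $M_{k+1}$ is $E_{k+1}$ minus a collar. Property (c) follows from (iii), the estimate $Y-\Theta_i=O(x^{-2})$ on the ends of $S_k$, and interior derivative estimates. \qed

\section{Construction of the minimal embedding}\label{sec:W}

Fix $Y$, $O$ and the tiles given by Proposition \ref{prop:Y}. Enumerate the lines of $\bigcup_kbM_k$ as $\gamma_1,\gamma_2,\ldots$. Each of them borders two distinct tiles. Let $Q$ be as in Section \ref{sec:weier}. By property (c), $Q/d\zeta^2\to-(1+\beta^2)/4$ in the half-strips, so $Q\not\equiv0$.

\subsection{Univalent models on the tiles}\label{sec:models}

Let $D$ be a tile. Its ends are half-strips. So there is a conformal coordinate $z$ mapping $D$ onto the closed unit disc minus boundary points $z_1,\dots,z_m$. By reflection, in the $j$-th end $z-z_j$ is a holomorphic function of $e^{-c\zeta}$ (or of its conjugate) with a simple zero at $0$, where $\pi/c$ is the width of the half-strip. Put $\varrho=\prod_j|z-z_j|$ and
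\[
K_D^\lambda=\{p\in D:|z|^2+\lambda\varrho^2\le1\}.
\]
For small $\lambda>0$ this set is convex in the coordinate $z$, contains the \emph{center} $z=0$, and is a closed subset of $N$ contained in $\Int D$. Its complement in $D$ consists of $m$ lenses, one along each line of $bD$. The lenses shrink to these lines as $\lambda\to0$, and in the ends their width is $O(\lambda e^{-cx})$.

By properties (a) and (c) we can fix $\lambda$ so small that $Y$ maps the lenses into $O$. Write $K_D=K_D^\lambda$. Property (c) also gives
\begin{equation}\label{eq:Q}
|Q|\le\mathrm{const}\cdot\varrho^{-2}|dz|^2\qquad\text{on }K_D.
\end{equation}

Let $H_i$ be the union of the two lenses along $\gamma_i$. It is an open strip in $Y^{-1}(O)$, and $Y$ has a limit at each of its two ends. The surface $N$ is the disjoint union of the sets $K_D$ and $H_i$.

Let $t$ be a M\"obius function of $z$ mapping the disc onto the upper half-plane, such that all $t_j=t(z_j)$ are finite. For $0<\sigma<1/(m+1)$ define, with principal branches,
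\[
f=(t+\ii)^{-\sigma}\prod_{j=1}^m(t-t_j)^{-\sigma}.
\]
Then $-(m+1)\sigma\pi<\arg f<0$. The derivative of $\log f$ with respect to $t$ has positive imaginary part. Integrating it along segments shows that $\log f$, and hence $f$, is univalent. On $K_D$ we have
\begin{equation}\label{eq:f}
|f|\asymp\varrho^{-\sigma},\qquad|df|\asymp\varrho^{-1-\sigma}|dz|.
\end{equation}
Along the real axis $\arg f$ is strictly increasing, with a jump at each $t_j$. Hence the cluster sets of $\arg f$ at different points $z_j$ are disjoint closed intervals.

\begin{lemma}[Stable univalence]\label{lem:univalent}
There is $\epsilon\in(0,1)$ with the following property. If a $\mathcal C^1$ map $W\colon K_D\to\C$ satisfies $|W-f|\le\epsilon|f|$ at the center and $|dW-df|\le\epsilon|df|$ on $K_D$, then $W$ is an injective immersion and $|W/f-1|<\sigma$.
\end{lemma}

\begin{proof}
By \eqref{eq:f}, the integral of $|df|$ over the segment from the center to $p\in K_D$ is at most a constant times $|f(p)|$. So $W/f-1=O(\epsilon)$. Also, $W$ is an immersion since $\epsilon<1$.

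Suppose that injectivity fails for maps $W_n$ with $\epsilon_n\to0$, say $W_n(p_n)=W_n(q_n)$ with $p_n\ne q_n$. We identify points with their $z$-coordinates. Then $f(p_n)/f(q_n)\to1$. By univalence of $f$, \eqref{eq:f} and the disjointness of the cluster intervals, a subsequence satisfies one of two alternatives. Either $p_n$ and $q_n$ converge to the same point of $K_D$, or they converge to the same $z_j$ and $(p_n-z_j)/(q_n-z_j)\to1$.

In both cases $f'/f'(p_n)\to1$ uniformly on the segment $[p_n,q_n]\subset K_D$. Therefore
\[
W_n(q_n)-W_n(p_n)=(1+o(1))f'(p_n)(q_n-p_n)\ne0,
\]
a contradiction.
\end{proof}

Assign pairwise disjoint open sectors in $\{|\arg W|<\pi/4\}$ to the tiles. For each $D$ choose $\sigma$ small and $\theta\in\R$ such that $e^{\ii\theta}f(1+\xi)$ lies in the sector of $D$ whenever $|\xi|<\sigma$. Let $\epsilon_D$ be given by Lemma \ref{lem:univalent}, and put $W_D=\Lambda e^{\ii\theta}f$. By \eqref{eq:Q} and \eqref{eq:f} we can choose $\Lambda>0$ so large that
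\begin{equation}\label{eq:dominate}
|Q|\le\tfrac18\epsilon_D|dW_D|^2\qquad\text{on }K_D.
\end{equation}

\begin{lemma}\label{lem:injective}
Let $W\colon N\to\C$ be smooth. Assume that, for every tile $D$,
\begin{equation}\label{eq:close}
|W-W_D|\le\epsilon_D|W_D|\ \text{ at the center},\qquad|dW-dW_D|\le\epsilon_D|dW_D|\ \text{ on }K_D.
\end{equation}
Then $(Y,W)$ is an injective immersion, and $W$ is proper on each $K_D$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:univalent}, $W$ is a proper injective immersion on each $K_D$, with values in the sector of $D$. So $W$ is an injective immersion on $\bigcup_DK_D$. All other points lie in $Y^{-1}(O)$. At such a point $Y$ is an immersion and takes a value which it takes nowhere else.
\end{proof}

\subsection{The period problem}

Let $D^+\subset\wt N$ be the lift of $D$ on which $z$ is holomorphic. For each zero of $Q$ in $N$, choose one of its two preimages, avoiding the interiors of all the $D^+$. Lemma \ref{lem:omega} then gives a solution $\omega_0$ of \eqref{eq:omega} without zeros in these interiors.

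For an odd function $h$, let $\vartheta(h)$ be the $1$-form on $N$ induced by $e^h\omega_0+\I^*(e^h\omega_0)$. Let $h_D$ be the odd function on $\pi^{-1}(K_D)$ which equals a branch of $\log(dW_D/\omega_0)$ in $D^+$. If $h$ is odd and $|h-h_D|\le\epsilon_D/4$, then \eqref{eq:omega} and \eqref{eq:dominate} give
\begin{equation}\label{eq:theta}
|\vartheta(h)-dW_D|\le\Big(\frac{\epsilon_D}2+\frac{e^{1/4}\epsilon_D}8\Big)|dW_D|\le\epsilon_D|dW_D|\qquad\text{on }K_D.
\end{equation}

Let $D$ and $D'$ be the tiles bordering $\gamma_i$. Choose an arc $c_i$ which crosses $H_i$ from $K_D$ to $K_{D'}$ and avoids the zeros of $Q$. Extend it inside $K_D$ and $K_{D'}$ to a path $e_i$ from the center of $D$ to the center of $D'$. Let $d_i$ be the value of $W_{D'}$ at the end of $e_i$ minus the value of $W_D$ at its start.

\begin{lemma}\label{lem:periods}
There is an odd $h\in\mathcal O(\wt N)$ such that $|h-h_D|\le\epsilon_D/4$ over every $K_D$, and $\int_{e_i}\vartheta(h)=d_i$ for every $i$.
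\end{lemma}

\begin{proof}
Put $F_i=N\setminus\bigcup_{j>i}H_j$ for $i\ge0$. The sets $F_0=\bigcup_DK_D$ and $F_{i-1}\cup c_i$ are admissible, and each of their components contains only finitely many of the $K_D$. Lemma \ref{lem:approx}(a) gives an odd $h_0\in\mathcal O(\wt N)$ with $|h_0-h_D|\le\epsilon_D/8$ over every $K_D$.

Let $\mathbb B$ be the closed unit disc. We construct odd functions $h_i\in\mathcal O(\wt N)$, $i\ge1$, depending continuously on $\tau=(\tau_1,\dots,\tau_i)\in\mathbb B^i$, such that for all $\tau$:
\begin{enumerate}[\rm(A)]
\item $|h_i|\le2^{-i}$ over $F_{i-1}$, and $|h_i|\le2^{-i}\epsilon_D/8$ over each $K_D$;
\item $\big|\int_{e_j}\vartheta(h_0+\dots+h_i)-d_j-\tau_j\big|<1$ for $1\le j\le i$.
\end{enumerate}

Assume that $h_0,\dots,h_{i-1}$ are given. Let $k$ be their sum and put $\omega=e^k\omega_0$. Parametrize a lift of $c_i$ by $s\in[0,1]$, and write $\omega=\omega_1\,ds$ and $\omega^*=\omega_2\,ds$ along it. The product $\omega_1\omega_2$ has no zeros and does not depend on $\tau$. For an odd continuous function $g$ over $c_i$ we have
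\[
\int_{c_i}\vartheta(k+g)=\int_0^1\big(e^g\omega_1+\overline{e^{-g}\omega_2}\,\big)\,ds.
\]
Put $r(\tau)=d_i+\tau_i-\int_{e_i\setminus c_i}\vartheta(k)$ and $\xi(s,\tau)=r(\tau)+\Lambda e^{2\pi\ii s}$. For large $\Lambda$ the function $\xi$ has no zeros. Since $[0,1]\times\mathbb B^i$ is simply connected, $\xi/\omega_1$ has a continuous logarithm. Taking this logarithm for $g$ would make the integral equal to
\[
\int_0^1\big(\xi+\overline{\omega_1\omega_2/\xi}\,\big)\,ds=r(\tau)+O(1/\Lambda).
\]
Fix a large $\Lambda$, and multiply the logarithm by a cutoff which vanishes near $s=0,1$ and equals $1$ outside very short intervals. We obtain a continuous family $g^\tau$ for which the integral is within $1/2$ of $r(\tau)$. Extend it by oddness to the other lift of $c_i$, and by zero over $F_{i-1}$.

Now approximate $g^\tau$ over $F_{i-1}\cup c_i$ by Lemma \ref{lem:approx}(a), with a small locally constant tolerance. Doing this for finitely many values of $\tau$ and using a partition of unity on $\mathbb B^i$ gives a continuous family $h_i$. If the tolerance is small enough, then (A) holds and so does (B) for $j=i$. For $j<i$ we have $e_j\subset F_{i-1}$, and the strict inequality (B) persists by compactness of the parameter space. This completes the induction.

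Every compact subset of $N$ lies in some $F_i$. By (A), the series $h^\tau=\sum_{i\ge0}h_i$ converges uniformly on compact sets, uniformly in $\tau\in\mathbb B^{\mathbb N}$. It satisfies $|h^\tau-h_D|\le\epsilon_D/4$ over $K_D$. By (B),
\[
\tau\longmapsto\Big(d_j+\tau_j-\int_{e_j}\vartheta(h^\tau)\Big)_{j\ge1}
\]
is a continuous self-map of the compact convex set $\mathbb B^{\mathbb N}$. The Schauder--Tychonoff theorem gives a fixed point $\tau$, and $h=h^\tau$ has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

Let $h$ be given by Lemma \ref{lem:periods}. The tiles are simply connected and meet along lines, so every loop through a center is homotopic to a product of the paths $e_i$ and their inverses. Hence $\vartheta(h)=dW$ for a function $W\colon N\to\C$ which agrees with $W_D$ at the center of every tile $D$. By \eqref{eq:theta}, condition \eqref{eq:close} holds. Lemma \ref{lem:injective} and Section \ref{sec:weier} show that
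\[
X=(Y,\Re W,\Im W)\colon N\to\R^4
\]
is an injective conformal minimal immersion.

\emph{Embeddedness.} Let $\Sigma$ be the set of limits of $Y$ at the ends of the lines $\gamma_i$. It is closed and discrete by Proposition \ref{prop:Y}(d), and it lies in $O$ by (a).

No point of $\Sigma$ is a value of $Y$. Indeed, suppose that $Y(p)\in O$. Then $Y$ maps a small neighborhood of $p$ onto a neighborhood of $Y(p)$, and it takes these values nowhere else. So $Y$ cannot tend to $Y(p)$ along a divergent sequence.

Now let $p_n$ be a divergent sequence in $N$ such that $X(p_n)$ converges. By (d), the sequence stays in finitely many tiles. Since $W$ is proper on each $K_D$, a subsequence tends to an end of some $H_i$. Hence $\lim Y(p_n)\in\Sigma$. Thus $X$ is a proper map into $(\R^2\setminus\Sigma)\times\R^2$, and therefore an embedding.

\emph{Completeness.} Suppose that a divergent path has finite length. Then $Y$ is bounded on it, so by (d) it stays in some $M_k$. It therefore tends to infinity in one of the half-strips in (c). There the induced metric has the form $\nu^2|d\zeta|^2$. Since $v$ is a coordinate function of the conformal map $X$, we have $\nu\ge(v_x^2+v_y^2)^{1/2}$, and the right-hand side tends to $1$ as $x\to\infty$. So the path has infinite length, a contradiction. \qed

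\section{Applications}

\subsection{Bordered surfaces}

\begin{proof}[Proof of Corollary \ref{co:bordered}]
Attach a collar to the boundary and extend a metric in the conformal class. This realizes the surface as a compact domain in an open conformal surface. Restrict the embedding given by Theorem \ref{th:main}.
\end{proof}

\subsection{Proper harmonic embeddings}

\begin{proof}[Proof of Theorem \ref{th:harmonic}]
We keep $Y$ and the notation of Section \ref{sec:models}. In each tile put $K_D'=K_D^{\lambda/2}$ and $K_D''=K_D^{\lambda/3}$. Let $H_i''\subset H_i$ be the closed strips which form the complement of $\bigcup_D\Int K_D''$.

The ends of $H_i$ lie in half-strips, so they correspond to two boundary points $z',z''$ under a Riemann map $z$ of $H_i$. The harmonic function $\phi_i=-\log|(z-z')(z-z'')|$ tends to $+\infty$ at both ends of $H_i''$.

The sets $\bigcup_DK_D''$ and $\bigcup_DK_D'\cup\bigcup_iH_i''$ are admissible. For any constants $\eta_D>0$, the function equal to $\eta_D\varrho^2$ in each tile is a tolerance on the first set. It is also a tolerance on the second set if we take the value $1$ on the $H_i''$. Lemma \ref{lem:approx}(b) gives harmonic functions $W_1,W_2$ on $N$ with
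\begin{gather*}
|W_1-\Re W_D|\le\eta_D\varrho^2\ \text{ on }K_D'',\qquad
|W_2-\Im W_D|\le\eta_D\varrho^2\ \text{ on }K_D',\\
|W_2-\phi_i|\le1\ \text{ on }H_i''.
\end{gather*}
Each point of $K_D$ is the center of a $z$-disc in $K_D'$ whose radius is comparable to $\varrho^2$ and on which $\varrho$ varies by a bounded factor. So $W=W_1+\ii W_2$ satisfies $|dW-dW_D|\le\mathrm{const}\cdot\eta_D|dz|$ on $K_D$. For small $\eta_D$, condition \eqref{eq:close} follows from \eqref{eq:f}. By Lemma \ref{lem:injective}, $(Y,W)$ is an injective harmonic immersion.

Since $|\arg W_D|<\pi/4$, the function $W_1$ is proper on each $K_D''$. The function $W_2$ is proper on each $H_i''$. Together with Proposition \ref{prop:Y}(d), this shows that $(Y,W)$ is proper.
\end{proof}

\begin{remark}[On properness in Theorem \ref{th:main}]\label{rem:proper}
In the last proof, $W_1$ and $W_2$ are uncontrolled on disjoint sets. In the minimal case they are coupled by \eqref{eq:omega}, and we control neither of them on the strips $H_i$, where $Y$ is bounded.

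This cannot be repaired merely by making $Y$ proper on the lines $\gamma_i$. The curve $Y(\gamma_i)$ would then separate the plane, and by Proposition \ref{prop:Y}(a) the line $\gamma_i$ would separate $N$. Separating lines can cut $N$ into polygons only if $N$ is simply connected. The existence of proper conformal minimal embeddings $N\hookrightarrow\R^4$ for all $N$ remains open.
\end{remark}

\end{document}
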